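\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kd}{\mathcal{D}}
\newcommand{\kg}{\mathcal{G}}
\newcommand{\kf}{\mathcal{F}}
\newcommand{\km}{\mathcal{M}}
\newcommand{\kv}{\mathcal{V}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\TT}{\mathsf{T}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
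\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\Large\bfseries\sffamily Autoequivalences of local del Pezzo surfaces\\ of Picard rank one}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
\small\noindent
Let $S$ be a del Pezzo surface of degree at least two which has Picard rank one, either over a field of characteristic zero or relative to a finite group. We show that the invariant derived autoequivalences of the local Calabi--Yau threefold $\omega_S$ are generated by standard ones and explicit spherical twists, and we classify the orthogonal orbits of spherical objects. For $S=\IP^2$ this proves a conjecture of Bayer and Macr\`i.
\end{quote}

\bigskip

\noindent
Autoequivalences commute with the Serre functor, so the non-standard ones live on the curves of canonical degree zero \cite{BO,Kawamata}. On a surface with big canonical or anti-canonical bundle these are $-2$-curves, and for chains of type $A$ their twists account for everything \cite{IU,BP}. On a threefold the curves may sweep out a surface. The basic case is a del Pezzo surface $S$, and the local model is the total space of $\omega_S$.

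For flopping curves there are classification results of Keating and Smith \cite{KS}, of Hara and Wemyss, and of Shimpi; see the survey \cite{HW}. Less is known when there is a compact divisor. Bayer and Macr\`i \cite{BM1} computed the autoequivalences of local $\IP^2$ which preserve a distinguished component of the stability manifold. They conjectured that there are no others, and asked about the remaining del Pezzo surfaces. Helices on these surfaces and the associated Calabi--Yau algebras are studied in \cite{BS,NV}.

We prove the conjecture, together with its analogue for all del Pezzo surfaces of Picard rank one and degree at least two (Theorems~\ref{thm:aut} and~\ref{thm:sph}). Such surfaces are the generic fibres of extremal del Pezzo fibrations. Theorem~\ref{thm:global} is an application to projective threefolds. In higher Picard rank the question remains open; see Remark~\ref{rem:open}.

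The proof moves the problem to a K3 surface which doubly covers $S$. If the branch curve is given by a quadric in the anti-canonical sections, then no Ext group is lost on the way (Theorem~\ref{thm:cover}). On the K3 surface we need an equivariant form of the results of Bayer and Bridgeland \cite{BB}. They decrease the width of an object, whereas we minimise its mass.

\section{Setup and Results}

\noindent
Let $k\subset\IC$ be a countable field. This covers all fields of characteristic zero, since the data below always descend to a countable subfield. Let $S$ be a del Pezzo surface of degree $d$ over $k$, and let $G$ be a finite, possibly trivial, group of $k$-automorphisms of $S$. From now on we extend scalars to $\IC$ and keep track of the action of $\kg:=G\times\Aut(\IC/k)$. We consider the conditions

\smallskip\noindent
\begin{tabular}{l @{\hspace{0.8em}} p{0.9\textwidth}}
(1) & $d\geq2$. \\
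(2) & $\Pic(S)^\kg=\IZ H$, with $H$ ample.
\end{tabular}

\smallskip\noindent
Under these conditions $S$ is $\IP^2$ or $\IP^1\times\IP^1$, or else $d\leq6$ and $H=-K_S$. Thus $e:=H^2$ lies between 1 and 6.

Let $X$ be the total space of $\omega_S$, with zero section $i\colon S\to X$. Let $\kd\subset D^b(X)$ be the subcategory of complexes supported on $S$. We write $h(E,F):=\sum_j\dim\Hom^j(E,F)$. Autoequivalences are assumed to come from dg functors. An autoequivalence is \emph{invariant} if it is defined over $k$ and commutes with each element of $G$ up to isomorphism. It is \emph{standard} if one of its shifts takes skyscraper sheaves to skyscraper sheaves.

An object $F\in\kd$ is \emph{spherical} if $\Hom^\bullet(F,F)=\IC\oplus\IC[-3]$. A \emph{block} is a finite $\kg$-orbit $\IE$ of spherical objects with $h(E,E')=0$ for $E\neq E'$. The spherical twists in the members of a block commute, and $\TT_\IE$ denotes their product. The \emph{basic blocks} are the images under $i_*$ of the following sets of bundles, tensored with any power of $\ko(H)$:

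\smallskip\noindent
\begin{tabular}{l @{\hspace{0.8em}} p{0.88\textwidth}}
(a) & $\{\ko_S\}$. \\
(b) & For $d=5$, the exceptional bundle $U$ of rank two with $c_1(U)=H$. For $d=6$, the two pull-backs of $\ko(1)$ along birational morphisms $S\to\IP^2$. \\
(c) & For $d=5,6,8$, the line bundles defining the conic fibrations of $S$, or their duals.
\end{tabular}

\smallskip\noindent
Let $B$ be the group generated by the twists in the basic blocks of types (a) and (b).

\begin{theorem}\label{thm:aut}
If $S$ satisfies (1) and (2), then every invariant autoequivalence of $\kd$ is the product of an element of $B$ and a standard autoequivalence.
\end{theorem}

In particular, for $d\neq5,6$ the only non-standard generator needed is $\TT_{\ko_S}$.

\begin{theorem}\label{thm:sph}
If $S$ satisfies (1) and (2), then every block in $\kd$ is mapped to a shift of a basic block by an element of $B$.
\end{theorem}

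\begin{theorem}\label{thm:global}
Let $W$ be a smooth, projective threefold over $k$ with an action of $G$. Let $S\subset W$ be a $\kg$-invariant del Pezzo surface of degree at least five which satisfies (2). Assume that $\omega_W|_S$ is trivial and that every curve $C$ with $K_W.C=0$ lies in $S$. Then every invariant autoequivalence of $D^b(W)$ is the product of an element of $B$ and an element of $(\Pic(W)\rtimes\Aut(W))\times\IZ[1]$.
\end{theorem}

\begin{remark}
For $S=\IP^2$ we take $G=1$, and every autoequivalence is invariant for a suitable $k$. Both $B$ and the standard autoequivalences preserve the distinguished component of \cite{BM1}. So all autoequivalences do, as conjectured there. By \cite[Theorem~3]{BM1} the group is $\IZ\times\Gamma_1(3)\times\Aut(\hat X)$, where $\hat X$ is the formal completion of $X$ along $S$.

Condition (2) also holds for the generic cubic surface over its field of coefficients. It holds for every surface of degree two with its Geiser involution, and for the toric surface of degree six with the automorphisms of its fan.
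\end{remark}

\begin{remark}\label{rem:open}
We do not treat degree one, where our double cover is singular. For $S\neq\IP^2$ we also do not describe the autoequivalences which fail to be invariant. Theorem~\ref{thm:cover} holds without (2), but Section~\ref{sec:mass} depends on it.
\end{remark}

\section{Spherical objects and the K3 double cover}

\noindent
In this section we assume only (1). Let $V:=H^0(\omega_S^{-1})$, which has no base points. Choose $f\in\Sym^2V$ with coefficients algebraically independent over $k$. The equation $y^2=f$ defines a smooth K3 surface $p\colon Y\to S$, with covering involution $\iota$.

Let $\Gamma$ be the group generated by $\iota$ and the stabiliser of $f$ in $\kg$. It acts on $Y$, and on $\kd$ with $\iota$ acting trivially. As $\Aut(\IC/\bar k)$ is transitive on the possible choices of $f$, the group $\Gamma$ surjects onto $G\times\mathrm{Gal}(\bar k/k)$.

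The group $\IC^*$ scales the fibres of $X$. We give the fibre coordinate $t$ weight one, so $f$ is a function of weight two on $X$. An \emph{admissible object} is a $\IC^*$-equivariant object $F$ of $\kd$ with $\Hom^{<0}(F,F)=0$ and $\End(F)=\IC$. Here and below, Hom spaces include all weights.

The complexes with these two properties on a smooth equivariant compactification of $X$ form an algebraic space $\mathfrak M$, see \cite{Lieblich}. A fixed point $F$ of $\IC^*$ in $\mathfrak M$ has an equivariant structure. Indeed, the pairs $(g,\,g^*F\cong F)$ form an extension of $\IC^*$ by $\IC^*$, and a splitting is a descent datum, which is effective because $\Hom^{<0}(F,F)=0$. The structure is unique up to a character. Spherical objects are isolated points of $\mathfrak M$, so they are equivariant and defined over $\bar k$.

\begin{theorem}\label{thm:cover}
There is an assignment $F\mapsto\Psi F\in D^b(Y)$ on isomorphism classes of admissible objects with the following properties.

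\smallskip\noindent
\begin{tabular}{c p{0.88\textwidth}}
(i) & $\Hom^n(\Psi E,\Psi F)\cong\bigoplus_{j+w=n}\Hom^j(E,F)_w$, where $w$ denotes the weight. \\
(ii) & $\Psi$ commutes with $\Gamma$. We have $\Psi(i_*E)=p^*E$ for simple sheaves $E$ on $S$, and $\supp\Psi F=p^{-1}(\supp F)$. \\
(iii) & If $E$ is spherical, then so is $\Psi E$, and $\Psi(\TT_EF)\cong\TT_{\Psi E}\Psi F$. \\
(iv) & If $E$ and $F$ are spherical and $\Psi F$ is a shift of $\Psi E$, then $F$ is a shift of $E$ in $\kd$.
\end{tabular}
\end{theorem}

The construction is Koszul duality for the sheaf of Clifford algebras $p_*\ko_Y$, as in \cite{Kuznetsov}. Part (i) is analogous to Tate's theorem on reduction modulo an element in the square of the maximal ideal \cite{Tate}. The idea of recognising a spherical object by its twist appears in \cite{KS}.

\begin{proof}
A \emph{lift} of $F$ is a bounded complex $(P,d)$ of equivariant coherent sheaves representing $F$, together with an operator $D=d+\eta_1+\eta_2+\cdots$. Here $\eta_n$ has bidegree $(1-2n,2n)$ with respect to degree and weight, and $D^2=-f$. Let $P_w$ be the part of weight $w$, a complex on $S$. We set
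\[ \Psi P:=\Big(\bigoplus_w p^*P_w,\ D+(-1)^{\deg}yt\Big), \]
graded by the sum of degree and weight. The differential has square zero since $(yt)^2=f$.

In each degree the filtration of $\Psi P$ by weight is finite. So a morphism of lifts whose leading term is a quasi-isomorphism induces a quasi-isomorphism under $\Psi$. For the same reason $\Psi P\in D^b(Y)$, and its class lies in $p^*K_0(S)$.

By \cite[Theorem~1.5]{BS} and the existence of geometric helices recalled there, a bundle on $S$ pulls back to a tilting bundle $T$ on $X$. Call a complex \emph{projective} if its terms are summands of sums of weight shifts of $T$. Every equivariant object has a bounded projective representative $P$, and then $\Hom(P,Q)$ computes $\Hom^\bullet$ if $Q$ is projective as well.

Let $A:=\Sym V$, and let $K\to\IC$ be a semi-free resolution by a weight graded, associative dg $A$-algebra. The obstructions to solving $d\eta+\eta^2=-f$, with $\eta=\sum\eta_n$ and $\eta_n\in K$ of the above bidegrees, lie in $H^{2-2n}(K)_{2n}=0$. Fix a solution. If $P$ is a projective representative of an admissible object, then $\tau_{\leq0}\End(P)$ is quasi-isomorphic to $\IC$. So there is a morphism of $A$-algebras $K\to\End(P)$, and the image of $\eta$ makes $P$ a lift.

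If $Q$ is any other lift of the same object, then the identity extends to a morphism of lifts from $P$ to a \v{C}ech resolution of $Q$. This is because the obstructions lie in $\Hom^{1-2n}(F,F)=0$. Hence $\Psi F:=\Psi P$ can be computed from any lift. This gives the first two claims of (ii); the isomorphism $\iota^*\Psi F\cong\Psi F$ is $(-1)^w$.

For (i), let $P$ and $Q$ be the projective lifts of $E$ and $F$ just constructed. We first show that $(\Hom(P,Q),[D,-])$ computes $\Hom^\bullet(\Psi P,\Psi Q)$. The sheaves $\mathcal Hom(P,Q)$ have no higher cohomology, so this is a local question on $S$. Write $O$ for the ring of functions on $S$ and $C=O\oplus Oy$ for that on $Y$. We let $t$ act through $(-1)^{\deg}t$ and use the sign rule for the total degree.

Let $M\to\Psi P$ be a finite projective resolution over $C$. Taking the coefficient of $y$ gives
\[ \Hom_C(M,\Psi Q)=\Hom_O(M,Q)=\Hom_{O[t]}(M[t],Q), \]
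and in particular a morphism $M[t]\to P$ of matrix factorisations. Modulo $t$ this is the composition $M\to\Psi P\to P/tP$. The second map has kernel $P\oplus tPy$, which is contractible. So $M[t]\to P$ is a homotopy equivalence modulo $t$, and hence a homotopy equivalence by the graded Nakayama lemma. This proves the claim.

Now $\Hom(P,Q)$ is a dg module over $K\otimes_AK^{\mathrm{op}}$, and $[D,-]=d+\zeta$ with $\zeta=\eta\otimes1-1\otimes\eta$. We have $d\zeta+\zeta^2=0$. The cohomology of $K\otimes_AK^{\mathrm{op}}$ is $\mathrm{Tor}^A(\IC,\IC)=\bigwedge V$, which lives in bidegrees $(-j,j)$. We look for $g=1+g_1+g_2+\cdots$, with $g_n$ of bidegree $(-2n,2n)$, such that $dg+\zeta g=0$. The obstruction to finding $g_n$ is a class of bidegree $(1-2n,2n)$, so it vanishes. As $\Hom(P,Q)$ is bounded, $g$ acts on it invertibly, and it intertwines $d$ with $d+\zeta$. This proves (i). Taking $E=\ko_x$ gives the claim on supports.

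If $E$ is spherical, then $h(\Psi E,\Psi E)=2$, so $\Psi E$ is spherical. Choose homogeneous cocycles $a_\nu$ which form a basis of $\Hom^\bullet(E,F)$. The $ga_\nu$ form a basis of $\Hom^\bullet(\Psi E,\Psi F)$, and the cone of their sum is a lift of $\TT_EF$. This proves (iii).

In the situation of (iv), parts (i) and (iii) give $h(E,F)=h(F,E)=2$ and $h(F,\TT_EF)=2$. By the triangle defining $\TT_EF$, the composition map
\[ \Hom^\bullet(E,F)\otimes\Hom^\bullet(F,E)\to\Hom^\bullet(F,F) \]
has rank two. So the identity of $F$ factors through shifts of $E$, and (iv) follows.
\end{proof}

\section{Proof of Theorems \ref{thm:aut} and \ref{thm:sph}}
\label{sec:proof}

\noindent
We now assume (1) and (2). The proof has four steps:

\smallskip\noindent
\begin{tabular}{@{} p{0.11\textwidth} @{} p{0.89\textwidth}}
Step 1: & Describe the invariant stability conditions on $Y$. \\
Step 2: & Classify the blocks. \\
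Step 3: & Carry the image of a skyscraper sheaf under an autoequivalence over to $Y$. \\
Step 4: & Compose with an element of $B$ so that points go to points.
\end{tabular}

\smallskip\noindent
Step 1 contains two statements whose proofs are postponed.

\medskip\noindent
\emph{Step 1.}
Let $N$ be the algebraic Mukai lattice of $Y$, so that $(v(E),v(F))=-\chi(E,F)$. A \emph{root} is a class of square $-2$. Put $H_Y:=p^*H$. By (2), the space $N_0:=N_\IR^\Gamma$ is spanned by $(1,0,0)$, $(0,H_Y,0)$ and $(0,0,1)$. It has signature $(2,1)$ and its orthogonal complement is negative definite. We write $\bar v$ for the projection of $v$ to $N_0$.

If $d\geq3$, then $\Sym^2V\to H^0(\omega_S^{-2})$ is onto, so the branch curve is very general. In that case $\Pic(Y)=p^*\Pic(S)$ by the Noether--Lefschetz theorem for double covers \cite{Buium}.

For $\tau$ in the upper half plane $\IH$, define
\[ Z_\tau(v):=\frac{(\exp(\tau H_Y),v)}{\sqrt{2e}\,\im\tau}. \]
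With this normalisation, $|Z_\tau(v)|$ is the length of the projection of $v\in N_\IR$ to the positive plane $\Pi_\tau\subset N_0$ spanned by the real and imaginary parts of $\exp(\tau H_Y)$. A \emph{hole} is a point $z\in\IH$ such that $Z_z(\delta)=0$ for some root $\delta$. We call such $\delta$ a root \emph{through} $z$. It has non-zero rank, because $H_Y$ is ample.

We use the following facts about Bridgeland's component $\Stab^\dagger(Y)$.
\begin{itemize}
\item It is a covering space of the set of suitably oriented central charges which span a positive plane and vanish on no root \cite[Theorem~1.1]{Bridgeland}.
\item If $\tau$ is neither a hole nor vertically below one, there is a unique $\sigma_\tau$ with central charge $Z_\tau$ for which all skyscraper sheaves are stable of phase 1 \cite[\S\S10--11]{Bridgeland}. The other stable objects of phase 1 are the $A[1]$, where $A$ is a $\mu$-stable bundle with $Z_\tau(A)$ real \cite{Huy2}.
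\item For every stability condition in $\Stab^\dagger(Y)$, each root is the class of a semistable object \cite[Theorem~6.8]{BM2}.
\end{itemize}

Let $\km$ be the connected covering of $\IH\setminus\{\text{holes}\}$ inside $\Stab^\dagger(Y)/\IC$ which contains the $\sigma_\tau$. The fixed locus of $\Gamma$ in $\km$ is open, closed and non-empty, so it is all of $\km$. We let words in the generators of $B$ act on $D^b(Y)$ through the twists in the pulled back bundles. By Theorem~\ref{thm:cover}(iii) this is compatible with $\Psi$.

Let $\kf\subset\IH$ be the closed region above the circles
\[ |\tau-n|^2=\tfrac1e, \qquad\text{and, if $e\geq5$,}\qquad |\tau-n-\tfrac12|^2=\tfrac14-\tfrac1e \qquad (n\in\IZ). \]
It has a cusp at $\infty$, with isotropic vector $u=(0,0,1)$. For $e=4$ it also has the cusp $\frac12$, with $u=(2,H_Y,2)$, and the integral translates of that cusp.

\begin{lemma}\label{lem:tile}
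All holes in $\kf$ lie on its boundary, and the roots of positive rank through any one of them are pairwise orthogonal. If one of these roots lies in $p^*K_0(S)$, then they are the classes of the pull-backs of a basic block. The translates under $B$ of the tile $\{\sigma_\tau\mid\tau\in\kf\text{ not a hole}\}$ cover $\km$.
\end{lemma}

Let $z\in\kf$ be a hole and let $\delta_1,\dots,\delta_n$ be the roots of positive rank through it. For central charges near $Z_z$, the $\pm\delta_j$ have smaller $|Z|$ than all other non-zero classes of square at least $-2$. Since the $\delta_j$ are orthogonal, a semistable object $A_j$ of class $\delta_j$ cannot be strictly semistable there. So $A_j$ is stable on the whole component which lies over a small neighbourhood of $z$ and meets the tile. We call the $A_j$ the \emph{light objects} at $z$.

Sums over $\Gamma$-orbits of the $\delta_j$ lie on the line $N_0\cap\Pi_z^\perp$, so there is only one orbit. After shifting, the $A_j$ are therefore conjugate and have the same phase. It follows that $h(A_j,A_l)=0$ for $j\neq l$.

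At the hole of a basic block, the light objects are shifts of the pulled back bundles, because these bundles are $\mu$-stable. For $p^*U$ this holds as it is $\mu$-semistable of odd slope, while all line bundles on $Y$ have even degree.

\begin{proposition}\label{prop:mass}
Let $F=F_1\oplus\dots\oplus F_\ell\in D^b(Y)$ be non-zero. Assume that $\Gamma$ permutes the summands transitively and that $h(F,F)\leq4\ell$. Then there is $\beta\in B$ such that one of the following holds.

\smallskip\noindent
\begin{tabular}{c p{0.88\textwidth}}
(i) & $\beta F$ lies in the category generated by the light objects at a hole in $\kf$. \\
(ii) & For some point of the tile and some cusp $u$ of $\kf$, every stable factor $M$ of $\beta F$ has $\bar v(M)\in\IR u$.
\end{tabular}

\smallskip\noindent
Moreover, the support of $F$ is either finite or all of $Y$.
\end{proposition}

In case (i), an indecomposable summand of $\beta F$ without negative self-extensions is a shift of some $A_j$. Indeed, it is built from shifts of a single $A_j$. If the highest and lowest shifts were different, they would give a non-zero endomorphism of negative degree.

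\medskip\noindent
\emph{Step 2.}
Let $\{E_1,\dots,E_\ell\}$ be a block. Normalise each equivariant structure so that the lowest weight in cohomology is zero. Then $F:=\bigoplus\Psi E_j$ satisfies the hypotheses of Proposition~\ref{prop:mass}, with $h(F,F)=2\ell$.

The class $v(\beta F)$ lies in $N_0$ and has negative square, so case (ii) does not occur. Hence each $\Psi(\beta E_j)$ is a shift of a light object. Its class lies in $p^*K_0(S)$, so by Lemma~\ref{lem:tile} the hole belongs to a basic block. Theorem~\ref{thm:cover}(iv) now proves Theorem~\ref{thm:sph}.

\medskip\noindent
\emph{Step 3.}
Let $\Phi$ be an invariant autoequivalence and put $F_x:=\Phi(\ko_x)$ for $x\in S$. The functor $\Phi$ acts on $\mathrm{HH}^0(\kd)=\hat R$, the completion of the anti-canonical ring at the vertex. By (1), $X$ is the normalised blow-up of the vertex. Hence $\Aut(\hat X)=\Aut(\hat R)$. So there is an automorphism $\psi$ of $\hat X$, defined over $k$, such that $r\in\hat R$ acts on $\Phi(M)$ as $\psi^*r$ acts on $M$.

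The functor $\Phi$ also acts on families, and so on the completion of $\mathfrak M$ along the locus of complexes supported on $S$. The skyscraper sheaves form an open subspace $\hat X$ of this completion. Since $S$ is proper, the set of $g\in\IC^*$ which map $\Phi(\hat X)$ into itself is Zariski open. It contains 1 and is closed under products, so it is all of $\IC^*$.

In this way we obtain a second action of $\IC^*$ on $\hat X$. Comparing the effect on $\hat R$, we see that it is conjugate under $\psi$ to the scaling action. Therefore $F_x$ is a fixed point of $\mathfrak M$, so it is admissible. Moreover $\Hom^\bullet(F_x,F_x)$ is an exterior algebra on three classes of degree one and weights $0,0,-1$. The last class $\theta_0$ is transverse to $S$.

By Theorem~\ref{thm:cover}(i), the self-extensions of $\Psi F_x$ have dimensions $2,4,2$ in degrees $0,1,2$. The algebra $\End(\Psi F_x)$ is spanned by 1 and $\theta:=g\theta_0$, with $g$ as in the proof of that theorem. Note that $\iota^*\theta=-\theta$, since all components of $\theta$ have odd weight.

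We claim that $\theta$ is invertible if $x\in S(\bar k)$. Up to shift, its cone $Q$ is a lift of $\Phi(\ko_Z)$, where $Z$ has length two and is transverse to $S$. Extend $Z$ to a curvilinear subscheme $Z'$ of length four. The branch curve contains no $\bar k$-point, so $\psi^*f$ generates the ideal of $Z$ in $Z'$.

Let $\vartheta\in\Hom^1(Q,Q)$ be a $d$-cocycle which represents the extension $\Phi(\ko_{Z'})$. On this extension, $\eta_1\oplus\eta_1$ is a homotopy between $\pm f$ and the off-diagonal map $[\eta_1,\vartheta]$. Hence $[\eta_1,\vartheta]$ is a unit in $\End(\Phi(\ko_Z))\cong\IC[t]/t^2$. This stays true if we replace $\vartheta$ by its component of weight $-2$. Then $[D,\vartheta]$ is null-homotopic and its leading term is a quasi-isomorphism. So $\Psi Q=0$, which proves the claim.

Being $\iota$-invariant, $\theta^2$ is a non-zero scalar. Thus for $x\in S(\bar k)$ the object $\Psi F_x$ is the sum of two indecomposable objects, which are exchanged by $\iota$.

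\medskip\noindent
\emph{Step 4.}
Let $O\subset S(\bar k)$ be a $\kg$-orbit. Normalise the equivariant structures as in Step~2 and put $F_O:=\bigoplus_{x\in O}\Psi F_x$. This object has $\ell=2|O|$ summands and $h(F_O,F_O)=4\ell$, so Proposition~\ref{prop:mass} applies. Case (i) would force the summands to be shifts of light objects. As there are no negative self-extensions, $\Hom^1(F_O,F_O)$ would then vanish, which is false. So we are in case (ii).

Suppose that $e=4$ and that the cusp is a translate of $\frac12$. The involution $\iota$ acts trivially on $N$, so a summand $F'$ of $\beta\Psi F_x$ has the isotropic class $\frac12v(\beta\Psi F_x)$. Its projection to $N_0$ is isotropic too, whence $v(F')\in\IZ u$. But $u$ pairs evenly with all of $N$. On the other hand $h(\ko_S,\ko_x)=2$ gives $h(\beta\Psi\Phi(\ko_S),F')=1$, a contradiction.

So $u=(0,0,1)$. Every stable factor of $\beta F_O$ then has rank zero and integral phase, so it is a shifted skyscraper sheaf. By Theorem~\ref{thm:cover}(ii), $\beta F_x$ has finite support for $x\in O$. It is therefore a shifted skyscraper sheaf \cite[Lemma~4.5]{HuyFM}.

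If $O'\subset S(\bar k)$ is another orbit, then $\beta F_{O'}$ is orthogonal to $\beta F_O$, so its support is not all of $Y$. By the last part of Proposition~\ref{prop:mass} its support is finite. Thus $\beta\Phi(\ko_x)$ is a shifted skyscraper sheaf for all $x\in S(\bar k)$. The set of $x\in S$ where this fails is closed and invariant under $\Aut(\IC/k)$. It has no $\bar k$-point, so it is empty. The shift is locally constant in $x$, and hence $\beta\Phi$ is standard.

This completes the proof of Theorem~\ref{thm:aut}, given Lemma~\ref{lem:tile} and Proposition~\ref{prop:mass}.

\begin{proof}[Proof of Lemma~\ref{lem:tile}]
Let $(r,\Delta,s)$ be a root through $z\in\kf$, with $r>0$. Write $\Delta_\perp$ for the component of $\Delta$ orthogonal to $H_Y$. From $\Delta^2=2rs-2$ and $erz^2-(\Delta.H_Y)z+s=0$ we get
\[ \re z=\frac{\Delta.H_Y}{2er},\qquad |z|^2=\frac{s}{er},\qquad (\im z)^2=\frac{2+\Delta_\perp^2}{2er^2}. \]
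After translating and dualising we may assume $0\leq\Delta.H_Y\leq er$. Since $z\in\kf$, we have $s\geq r$. For $d\geq3$ write $\Delta=p^*L$, so that $L^2=rs-1$.

Suppose $e=4$. Then $L_\perp$ lies in the dual of the root lattice $D_5$, whose non-zero vectors have square at most $-1$. Hence $L=aH$ with $0\leq2a\leq r$ and $4a^2=rs-1\geq r^2-1$. So $r$ is odd, and this forces $r=1$ and $L=0$.

For $e=1,2,3,5,6$ the minimum of $(\im z)^2$ on $\kf$ is $\frac34,\frac14,\frac1{12},\frac1{25},\frac1{18}$ respectively. So $r=1$, or else $r=2$ and $e\in\{3,5\}$. We use the Hodge index theorem and the congruence $L^2\equiv L.K_S$ modulo 2.
\begin{itemize}
\item If $r=1$ and $d\geq3$, then $L^2\geq0$ and $0\leq L.H\leq e/2$. So $L=0$, or $L$ is a conic class and $d\in\{5,6,8\}$, or $d=6$ with $L^2=1$ and $L.H=3$.
\item If $r=2$ and $e=5$, then $L.H=5$. Now $|z|^2>\frac14$ gives $s\geq3$, hence $L=H$. This is $v(p^*U)$.
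\item If $r=2$ and $e=3$, then the root is $(2,H_Y,2)$. It is not in $p^*K_0(S)$, where $s\equiv r+L^2$ modulo 2.
\item If $d=2$, then either $\Delta=0$, or $\Delta^2=0$ and $\Delta.H_Y\in\{1,2\}$. Degree one is impossible, as $H_Y$ is ample and has no base points. In degree two the congruence shows that $\Delta$ is not a pull-back.
\end{itemize}
Thus the holes of types (a) and (b) are the tops of the boundary arcs of $\kf$, and all other holes in $\kf$ are corners. At each hole the roots of positive rank all have the same rank. If two of them were not orthogonal, their sum or difference would be a root of another rank through the same hole. This proves the first two claims.

Let $z$ be the top of an arc, with block $\IE$ and light objects $A_j$. The twist $\TT_\IE$ acts on $\IH$ as the half-turn about $z$. Take a small neighbourhood of $Z_z$ among all central charges, invariant under the reflections in the $\delta_j$. Over it, the stability conditions for which all skyscraper sheaves are stable, of a common phase near 1, form a connected set. Let $\kv$ be the component of the preimage which contains this set.

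By \cite[Theorem~12.1]{Bridgeland}, the set has a wall on which all $\TT_{A_j}(\ko_y)$ are stable of that phase. So $\TT_{A_j}$ preserves $\kv$. A loop around $\delta_j^\perp$ changes the phase of $A_j$ by 2 and leaves the other phases alone. Hence a point of $\kv$ is determined by its central charge and the phases of the $A_j$.

Now $\TT_\IE$ changes all these phases by 1. So does a half-turn over the top of $z$, up to sign. Therefore, along each half of the arc, the tile is adjacent to its image under $\TT_\IE$ or $\TT_\IE^{-1}$. The translates of $\kf$ are locally finite in $\IH$, so a general path in $\km$ which starts in the tile stays within its translates.
\end{proof}

\section{Masses and proof of Proposition \ref{prop:mass}}
\label{sec:mass}

\noindent
Throughout this section, $F$ is as in Proposition~\ref{prop:mass}. We begin with a refinement of Mukai's lemma; compare \cite[Corollary~2.8]{Mukai} and \cite[\S2]{BB}.

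\begin{lemma}\label{lem:cos}
Suppose that $F$ has a filtration, compatible with its decomposition, with factors $M_1,\dots,M_q$, where $M_1$ is the subobject. Let $\gamma_1>\dots>\gamma_q$ be real numbers and give $\Hom^j(M_a,M_b)$ the level $j+\gamma_b-\gamma_a$. Assume that all spaces of negative level vanish. Then
\[ \bw:=\sum_a\exp(-\pi\sqrt{-1}\,\gamma_a)\,v(M_a) \quad\text{satisfies}\quad (\bw,\overline{\bw})\leq0, \]
and the spaces of level one have total dimension at most $2\ell$.
\end{lemma}

\begin{proof}
By Serre duality, all non-zero spaces have level in $[0,2]$. The number $-(\bw,\overline\bw)$ is the sum of $\cos\pi\lambda$ over a basis of these spaces, where $\lambda$ denotes the level.

Write $F$ as a twisted complex and filter its endomorphisms by $\gamma_b-\gamma_a$. This gives a spectral sequence from $\bigoplus\Hom^\bullet(M_a,M_b)$ to $\Hom^\bullet(F,F)$ whose differentials raise the level by more than one. In particular, the classes of level one survive. If $0\leq\lambda<\lambda'-1\leq1$, then $\cos\pi\lambda+\cos\pi\lambda'>0$. So the sum of cosines does not increase from one page to the next.

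The identities of the summands give $\ell$ surviving classes of level zero. Let $M\to F_j$ be the first non-zero step in the filtration of a summand. By Serre duality $\Hom^2(F_j,M)\to\Hom^2(F_j,F_j)$ is non-zero, and its image has level two. This gives $\ell$ surviving classes of level two. At most $2\ell$ further classes survive, and each contributes at least $-1$.
\end{proof}

In particular, let $F^\circ$ be the sum of the cohomology objects of $F$ for a bounded t-structure. Then
\begin{equation}\label{eq:mukai}
v(F^\circ)^2\leq0 \qquad\text{and}\qquad \dim\Hom^1(F^\circ,F^\circ)\leq2\ell.
\end{equation}
Take the standard t-structure and suppose that $F^\circ$ is a torsion sheaf. Then $c_1(F^\circ)$ is a multiple of $H_Y$ of non-positive square, so it vanishes. This proves the last claim of the proposition.

For $\sigma\in\km$, let $M_a$ be the stable factors of $F$, with phases $\phi_a$. We consider the mass and the vector
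\[ m_\sigma(F):=\sum|Z(M_a)|, \qquad \bw_\sigma:=\sum\exp(-\pi\sqrt{-1}\,\phi_a)\,v(M_a). \]
Since $F$ and $\sigma$ are invariant, $\bw_\sigma\in N_0\otimes\IC$. Also $Z(\bw_\sigma)=m_\sigma(F)$.

The $M_a$ remain stable near $\sigma$. By the triangle inequality for masses \cite{Ikeda}, $m(F)\leq\sum|Z(M_a)|$ near $\sigma$. Hence along any path the upper right derivative satisfies
\begin{equation}\label{eq:der}
\dot m(F)\leq\re\dot Z(\bw_\sigma).
\end{equation}
A stable class has $v^2\geq-2$, so its component orthogonal to $\Pi_\tau$ has length at most $(|Z_\tau(v)|^2+2)^{1/2}$. There are two consequences. Over a compact subset of $\IH$, only finitely many stable classes have $|Z|$ below a given bound. And near a given point $z$, the functions $\log|Z(v)|$, for stable classes with $Z_z(v)\neq0$, have uniformly bounded derivative.

Let $m_0$ be the infimum of $m_\sigma(F)$ over $\km$. By Lemma~\ref{lem:tile} there are $\beta_\nu\in B$ and $\tau_\nu\in\kf$ such that $m_{\sigma_{\tau_\nu}}(\beta_\nu F)\to m_0$. Tensoring with $\ko(H_Y)$ translates the tile and normalises $B$. So we may assume that $\tau_\nu$ converges to a cusp or to a point $z\in\kf$.

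\medskip\noindent
\emph{The limit is a cusp $u$.}
The projections $\bar v$ of the stable factors lie in a fixed lattice. Their components in $\Pi_{\tau_\nu}$ and in its orthogonal complement have bounded length, while those of $u$ tend to zero. So $(\bar v,u)=0$ for large $\nu$.

The form on $u^\perp\subset N_0$ is positive semi-definite with kernel $\IR u$. Apply \eqref{eq:mukai} to the heart whose top phase is that of $u$. We find that the class of $(\beta_\nu F)^\circ$ lies in $\IR u$. Hence all stable factors have central charge in $\IR Z(u)$. Since $Z$ is injective on $u^\perp$, we are in case (ii).

\medskip\noindent
\emph{The limit $z$ is not a hole.}
The numbers $m_{\sigma_z}(\beta_\nu F)$ converge to $m_0$ and lie in a closed discrete set. So the infimum is attained. At a minimum, \eqref{eq:der} shows that $\bw_\sigma$ is orthogonal to the line $N_0\cap\Pi_z^\perp$. Thus $\bw_\sigma$ is a non-zero vector of $\Pi_z\otimes\IC$. This contradicts Lemma~\ref{lem:cos}, applied to the Harder--Narasimhan filtration.

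\medskip\noindent
\emph{The limit $z$ is a hole.}
Let $A=A_1,\dots,A_n$ be the light objects. Their common mass $\epsilon>0$ and phase $\theta\in\IR$ are coordinates on the component of $\km$ over a punctured disc around $z$. We call all stable objects other than shifts of the $A_j$ \emph{heavy}. We assume that (i) fails, so that there is always a heavy factor, and derive a contradiction.

Along a path on which $\epsilon$ does not increase, $\log m$ increases by at most a constant times the length. So $m(\beta_\nu F)$ has a limit $m_\nu$ as $\epsilon\to0$, which does not depend on $\theta$, and $m_\nu\to m_0$. For the moment fix $\nu$ and write $F$ for $\beta_\nu F$. When $\theta$ is bounded and $\epsilon$ is small, the stable factors of $F$ have only finitely many classes.

Call $\phi\in\IR$ \emph{general} if no non-zero value of $Z_z$ on $N$ has phase $\phi$ modulo $\IZ$. Let $\phi$ be general, $\theta\in(\phi-1,\phi]$ and $\epsilon$ small. Then no heavy factor has phase in $\phi+\IZ$. So the sum $F_\phi$ of the cohomology objects of $F$, for the heart with phases in $(\phi-1,\phi]$, does not depend on $(\epsilon,\theta)$. Put
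\[ \kappa(\phi):=\chi(A,F_\phi), \qquad a(\phi):=\dim\Hom(A,F_\phi). \]
At $\theta=\phi$ the top Harder--Narasimhan factor of $F_\phi$ is $\bigoplus_jA_j^{\oplus a(\phi)}$. When $\theta$ increases slightly, this becomes the bottom factor of $F_{\phi+1}$, and all other factors are shifted by one. Therefore
\begin{equation}\label{eq:cross}
\dim\Hom(F_{\phi+1},A)=a(\phi), \qquad \kappa(\phi)+\kappa(\phi+1)=4a(\phi).
\end{equation}
In particular, the number of light factors stays bounded as $\epsilon\to0$ with $\theta$ general. So $m_\nu$ is a sum of numbers $|Z_z(v)|$ with $v^2\geq-2$. These sums form a closed discrete set, so we may choose $\nu$ with $m_\nu=m_0$.

A factor $M$ of phase $\phi_a\in[\theta,\theta+1)$ contributes $\chi(A,M)$ to $\kappa(\phi)$ for $\phi>\phi_a$, and $-\chi(A,M)$ for $\phi<\phi_a$. For the outward radial direction and $\epsilon\to0$, the right hand side of \eqref{eq:der} thus tends to a positive multiple of
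\[ \sum_a\chi(A,M_a)\cos\pi(\phi_a-\theta)=\frac\pi2\int_\theta^{\theta+1}\kappa(\phi)\sin\pi(\phi-\theta)\,d\phi . \]
As $m_0$ is the infimum, this integral is non-negative for general $\theta$, and by continuity for all $\theta$. We show that the step function $\kappa$ cannot have this property.

Suppose first that $\kappa\geq0$ everywhere. Choose $\phi$ with $\kappa(\phi)$ minimal. By \eqref{eq:cross}, both $a:=\dim\Hom(A,F_\phi)$ and $b:=\dim\Hom(F_\phi,A)$ are at least $\kappa(\phi)/2$. At $\theta=\phi$ the $A_j$ are distinct simple objects of the heart, so
\[ \bigoplus_j\Hom(F_\phi,A_j)\otimes\Hom(A_j,F_\phi)\to\End(F_\phi) \]
is injective. By transitivity, every summand of $F$ has a heavy factor. So the $\ell$ projectors are linearly independent modulo the image. With \eqref{eq:mukai} we get
\[ \chi(F_\phi,F_\phi)\geq2(nab+\ell)-2\ell\geq n\kappa(\phi)^2/2. \]
On the other hand, $v(F_\phi)$ lies in $N_0=\Pi_z\oplus\IR\sum\delta_j$. This gives
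\[ \chi(F_\phi,F_\phi)=n\kappa(\phi)^2/2-|Z_z(F_\phi)|^2 . \]
There is a heavy factor, so $Z_z(F_\phi)\neq0$, a contradiction.

Hence $\kappa(\phi_2)<0$ for some $\phi_2$. As the integrals are non-negative, the largest interval around $\phi_2$ on which $\kappa\leq0$ has length less than one. So there are general $\phi_1<\phi_2<\phi_3<\phi_1+1$ such that the values $\kappa_j:=\kappa(\phi_j)$ have signs $+,-,+$.

Take $\theta\in(\phi_3-1,\phi_1)$ and shift all factors of $F$ into $(\phi_3-1,\phi_3]$. Let $x_0,x_1,x_2\in N_0$ be the total classes of those with phase in $(\phi_3-1,\phi_1]$, $(\phi_1,\phi_2]$ and $(\phi_2,\phi_3]$. Then
\[ 2\chi(A,x_0)=\kappa_1+\kappa_3,\qquad -2\chi(A,x_1)=\kappa_1-\kappa_2,\qquad 2\chi(A,x_2)=\kappa_3-\kappa_2. \]
These three numbers are the side lengths of a non-degenerate triangle. So there are $0<\alpha<\alpha'<1$ such that
\[ \bw:=x_0+\exp(-\pi\sqrt{-1}\,\alpha)\,x_1+\exp(-\pi\sqrt{-1}\,\alpha')\,x_2 \]
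is orthogonal to $v(A)$. This means $\bw\in\Pi_z\otimes\IC$.

Now cut the Harder--Narasimhan filtration only at the phases $\phi_j+\IZ$. Give the pieces in our three intervals the numbers $\gamma=0,\alpha,\alpha'$, and extend this by integral translation. Lemma~\ref{lem:cos} applies and gives $(\bw,\overline\bw)\leq0$, so $\bw=0$. Taking imaginary parts, a positive combination of $x_1$ and $x_2$ vanishes. But these are the classes of non-zero objects with phases in an interval of length less than one. This contradiction proves Proposition~\ref{prop:mass}.

\section{Projective threefolds and proof of Theorem \ref{thm:global}}

\noindent
By adjunction, the normal bundle of $S$ in $W$ is $\omega_S$. For $j\geq1$ we have $H^1(\omega_S^{-j})=0$ and
\[ H^1(T_S\otimes\omega_S^{-j})=H^1(\Omega^1_S\otimes\omega_S^{-j-1})=0, \]
since del Pezzo surfaces of degree at least five satisfy Bott vanishing \cite{Totaro}. These groups contain the obstructions to identifying the formal neighbourhood of $S$ with $\hat X$, see \cite{Grauert}. The identification can be made over $k$ and, by averaging, $G$-equivariantly. So the subcategory of $D^b(W)$ supported on $S$ is $\kd$, and the twists generating $B$ are defined on all of $D^b(W)$.

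The rest is the support argument used for surfaces in \cite{IU} and \cite[\S3]{BP}. If $M\otimes\omega_W\cong M$, then every curve in $\supp M$ has canonical degree zero. If moreover $\End(M)=\IC$, then $\supp M$ is connected. So it is either a point or contained in $S$.

Let $\Phi$ be an invariant autoequivalence of $D^b(W)$. It commutes with $-\otimes\omega_W$, and a spherical object is never supported at a point. Hence $\Phi$ and $\Phi^{-1}$ map the line bundles on $S$ into $\kd$. These generate $\kd$, so $\Phi$ restricts to $\kd$. By Theorem~\ref{thm:aut}, after composing with an element of $B$ we may assume that the restriction is standard.

For $x\notin S$, the object $\Phi(\ko_x)$ is orthogonal to $\kd$. So its support avoids $S$ and must be a point. Thus $\Phi$ takes all skyscraper sheaves to shifted skyscraper sheaves. By \cite[Corollaries~5.23 and~6.14]{HuyFM} it lies in $(\Pic(W)\rtimes\Aut(W))\times\IZ[1]$. This proves Theorem~\ref{thm:global}.

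\begin{example}
Let $W=\IP(\ko_S\oplus\omega_S)$. Then $-K_W$ is twice the section at infinity. It is nef and big, and has degree zero exactly on the curves in the zero section. Here the formal neighbourhood is $\hat X$ by construction, so the conclusion of Theorem~\ref{thm:global} holds for every $S$ satisfying (1) and (2).

For $S=\IP^2$ no invariance is needed. Thus all autoequivalences of the toric threefold $\IP(\ko\oplus\ko(-3))$ are generated by shifts, line bundles, automorphisms and the single twist $\TT_{\ko_S}$.
\end{example}

\end{document}
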